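# Robustness is high confidence: a reduction for all Gaussian testing and estimation problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many samples does a statistical task need when an adversary may inspect the data and replace an $\varepsilon$-fraction of it? We answer this for every testing problem and every metric estimation problem about Gaussian data, with arbitrary unknown means and covariances. Tolerating the corruption is equivalent to solving the *uncorrupted* problem with failure probability $e^{-n\varepsilon^2}$. The equivalence loses universal constants and a factor $\log(1/\varepsilon)$ in $\varepsilon$, and nothing that depends on the dimension or the hypotheses. As applications, we find the robust sample complexity of sparse mean testing (also with unknown covariance), sparse regression testing and covariance testing, up to this factor. The main tool is a new moment inequality for random sections of the Grassmannian.

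## 1. Introduction

Throughout, $c,C$ are positive universal constants that may change from line to line, and $|\cdot|$ is the Euclidean norm on vectors.

A *Gaussian testing problem* is any pair $\mathcal H_0,\mathcal H_1$ of disjoint families of Gaussian laws on $\mathbb R^d$. A test is a Borel map $\phi:(\mathbb R^d)^n\to[0,1]$, giving the probability of rejection. Its $\varepsilon$-robust error is
$$\max_{j\in\{0,1\}}\ \sup_{P\in\mathcal H_j}\ \mathbb E_{X\sim P^n}\sup_{Y:\ d_H(X,Y)\le\varepsilon n}|\phi(Y)-j|,$$
where $d_H$ counts the sample points that differ. This is the strong (adaptive) contamination model. Suprema and Hamming distances of this kind are universally measurable. The *clean* error is the case $\varepsilon=0$. Define, with $\min\emptyset=\infty$:

- $n_{\rm rob}(\varepsilon)$, the least $n$ for which some test has $\varepsilon$-robust error at most $1/3$;
- $n_{\rm conf}(\eta)$, the least $n$ for which some test has clean error at most $\frac13e^{-n\eta^2}$.

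### 1.1 Previous results

High-dimensional robust testing has been studied one problem at a time. Below, $\gamma$ is the separation between the hypotheses.

- **Mean testing.** Diakonikolas, Kane and Stewart [DKS] showed that constant contamination raises the sample complexity from $\sqrt d$ to $d$. The rate $\sqrt d/\gamma^2+d\varepsilon^2/\gamma^4$, up to polylogarithmic factors, is due to Narayanan [N] and Canonne, Hopkins, Li, Liu and Narayanan [CHLLN]. Li and Neykov [LN] extended it to quadratically convex orthosymmetric constraints.
- **Sparse models.** George and Canonne [GC] proved a lower bound of order $(\varepsilon/\gamma)^4s\log(ed/s)$ for $s$-sparse mean testing. For sparse regression they proved $\Omega(\min\{s\log d,\gamma^{-4}\})$ when $\varepsilon\asymp\gamma$ and $s=d^{1-\delta}$. They asked for the true dependence on $\varepsilon,\gamma$, and for the case of unknown covariance. The closely related differentially private problems were recently solved up to polylogarithmic factors [DPR].
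- **Covariance testing.** The clean rate is $d/\gamma^2$ [CM]. Diakonikolas and Kane [DK] proved a lower bound $\Omega(d^2)$ for constant $\varepsilon,\gamma$.

There are general results on robust estimation based on metric entropy, for example [CGR]. They do not capture problems in which testing is cheaper than learning.

It is also known that robustness implies high confidence, by concentration of measure; see Marton [M], and Cherapanamjeri and Lee [CL]. Conversely, a union bound over the corrupted set shows that clean error $e^{-Cn\varepsilon\log(1/\varepsilon)}$ implies robustness. For general distributions the exponent $n\varepsilon$ cannot be lowered. For instance, Bernoulli$(0)$ and Bernoulli$(\varepsilon/4)$ can be distinguished with error $e^{-n\varepsilon/4}$, but cannot be distinguished robustly.

### 1.2 New results

For Gaussians the correct exponent is $n\varepsilon^2$, whatever the hypotheses. Put
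$$L=\begin{cases}\sqrt{\log(1/\varepsilon)}&\text{if all laws in the problem have the same covariance,}\\ \log(1/\varepsilon)&\text{otherwise.}\end{cases}$$

**Theorem 1 (testing).** For every Gaussian testing problem and every $0<\varepsilon\le c$,
$$c\,n_{\rm conf}(c\varepsilon)\ \le\ n_{\rm rob}(\varepsilon)\ \le\ C\,n_{\rm conf}(C\varepsilon L).$$

The upper bound is the new part. It follows from a black-box reduction that applies to the estimation of any parameter or functional.

**Theorem 2 (estimation).** There is a universal constant $C_0\ge12$ with the following property. Let $\mathcal P$ be a family of Gaussian laws and $\tau$ a map from $\mathcal P$ to a separable metric space. Let $r>0$ and $0<\varepsilon\le1/400$. All guarantees below are for every $P\in\mathcal P$.

(a) Suppose an estimator using $m$ clean samples is within $r$ of $\tau(P)$ with probability at least $1-e^{-K}$, where
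$$C_0(1+m\varepsilon^2L^2)\le K\le m.$$
Then there is a randomized estimator using $192m$ samples that, with probability at least $1-2e^{-K/4}$, is within $3r$ of $\tau(P)$ simultaneously for all $\varepsilon$-corruptions of the sample.

(b) Conversely, suppose an estimator using $n$ samples has $\varepsilon$-robust error at most $1/3$, where an error means missing $\tau(P)$ by more than $r$. Then some estimator using $n$ clean samples is within $3r$ with probability at least $1-3e^{-n\varepsilon^2}$.

**Corollary 3 (free robustness and privacy).** Suppose a Gaussian testing problem can be solved with error $1/3$ from $m_0$ clean samples. Then $Cm_0$ samples suffice to solve it

- in the presence of $\sqrt{m_0}/\log(2m_0)$ adversarial points, or
- with pure $\xi$-differential privacy, for any $\xi\ge\log(2m_0)/\sqrt{m_0}$.

The standard generic construction of a private test multiplies the sample size by $1/\xi$ [CDK]. Both thresholds in Corollary 3 are optimal up to the logarithm: $O(m_0)$ samples from $N(0,1)$ and from $N(m_0^{-1/2},1)$ can be coupled to differ in $O(\sqrt{m_0})$ places on average.

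Theorem 1 turns robust testing into a calculation with no adversary in it. We carry this out for four problems. Let
$$F(\eta)=\frac{s}{\gamma^2}\log\Big(1+\frac{\sqrt d}{s}+\frac{d\eta^2}{s\gamma^2}\Big).$$

| | Data | Null | Alternative | Rate $\Phi(\eta)$ |
|---|---|---|---|---|
| (M) | $N(\theta,I)$ | $\theta=0$ | $\theta$ is $s$-sparse, $\lvert\theta\rvert\ge\gamma$ | $F(\eta)$ |
| (U) | $N(\theta,\Sigma)$, unknown $\Sigma\preceq I$ | $\theta=0$ | as in (M) | $F(\eta)$ |
| (R) | $x\sim N(0,I)$, $y=\langle x,\theta\rangle+N(0,1)$ | $\theta=0$ | as in (M) | $F(\eta)$ if $\eta>\gamma^2$; otherwise $\min\{F(\eta),\gamma^{-4}\}$ |
| (C) | $N(0,\Sigma)$ | $\Sigma=I$ | $\lVert\Sigma-I\rVert_F\ge\gamma$ | $d/\gamma^2+d^2\eta^2/\gamma^4$ |

**Theorem 4.** Let $d\ge2$, $1\le s\le d$, $0<\gamma\le1/2$ and $0<\varepsilon\le c\gamma$. In each of the four problems,
$$c\,\Phi(c\varepsilon)\le n_{\rm rob}(\varepsilon)\le C\,\Phi\big(\min\{\gamma,\,C\varepsilon L\}\big).$$

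Up to the factor $L$, this answers both questions of [GC], the second for covariances of bounded operator norm.

- The clean phase transition at $s\asymp\sqrt d$ moves to $s\asymp\sqrt d+d\varepsilon^2/\gamma^2$. The scaling $\varepsilon^2/\gamma^4$ conjectured in [GC] holds above this point. Below it, $\varepsilon$ appears only inside a logarithm, which bounds with polylogarithmic slack in $d$ cannot detect.
- For regression with $\varepsilon=c\gamma$ and small $\gamma$, the complexity is $\Theta(s\log(ed/s)/\gamma^2)$. In particular, the cap $\gamma^{-4}$ in the earlier lower bound is not attained there.

**Limitations.** The reduction is not computationally efficient. I do not know whether $L$ can be removed from Theorem 1. This factor can matter near the largest tolerable $\varepsilon$, and Theorem 4 handles that range separately.

### 1.3 Idea of the proof

It suffices to handle an adversary who only deletes points. A union bound over the deleted set costs $\varepsilon n\log(1/\varepsilon)$ in the exponent. We apply a random rotation to the surviving sample points, keep a constant fraction of the results, and run the clean procedure on them. The conditional failure probability then has a controlled $q$-th moment, with $q$ about $1/\varepsilon$ up to a logarithm. This divides the cost of the union bound by $q$.

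For known covariance, the moment bound is Gaussian hypercontractivity. For unknown covariance it is the inequality of the next section.

## 2. Random sections of the Grassmannian

Spheres and Grassmannians carry their uniform probability measures. Write $\mathrm{Gr}_M(E)$ for the set of $M$-dimensional subspaces of $E$. For a function $f$ on $\mathrm{Gr}_M(\mathbb R^N)$, let $f_E$ be its average over $\mathrm{Gr}_M(E)$.

For a positive Borel function, put $\operatorname{osc}f=\log(\sup f/\inf f)$. Restricting or rescaling $f$ does not increase this quantity. If $\mathbb Ef=1$ and $\operatorname{osc}f\le\beta$, then $f\le e^\beta$, so
$$\|f\|_{p/(p-1)}\le e^{\beta/p}\qquad(p>1).\tag{1}$$

**Theorem 5.** Let $1\le M\le N/4$, $k\le N/2$ and $K\ge1$. Let $f>0$ on $\mathrm{Gr}_M(\mathbb R^N)$ satisfy $\operatorname{osc}f\le K$. If $E$ is a uniformly random subspace of codimension $k$, then
$$\mathbb E\,(f_E/\mathbb Ef)^q\le4^k\qquad\text{for }q=\tfrac1{131}\sqrt{N/K}.$$

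Let $\mathcal R\varphi(u)$ be the average of $\varphi$ over $S^{N-1}\cap u^\perp$, where $N\ge3$. We use three classical facts.

**Nelson's inequality** [Ne]. Let $\zeta,\zeta'$ be jointly Gaussian standard vectors with cross-covariance $\rho I$. If $p\ge2$ and $\rho^2(p-1)\le1$, then $\|\mathbb E[b(\zeta')\mid\zeta]\|_p\le\|b(\zeta')\|_2$.

In particular, a homogeneous harmonic polynomial $h$ of degree $j$ satisfies $\|h\|_p\le(p-1)^{j/2}\|h\|_2$ in Gaussian space. The same bound holds on the sphere, by polar coordinates and $\||\zeta|^j\|_p\ge\||\zeta|^j\|_2$.

**The Funk–Hecke formula** (see [KR]). The operator $\mathcal R$ annihilates spherical harmonics of odd degree. It multiplies those of degree $2\ell$ by $(-1)^\ell\lambda_\ell$, where
$$\lambda_\ell=\prod_{j=1}^{\ell}\frac{2j-1}{N+2j-3}.$$
The $\lambda_\ell$ decrease, and $\lambda_\ell\le(\ell/(N-1))^\ell$ by the AM–GM inequality.

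**Busemann's intersection inequality** (see [G]). Among star bodies $B\subset\mathbb R^N$ of given volume, the centered ball maximizes $\mathbb E_u\operatorname{vol}_{N-1}(B\cap u^\perp)^N$. For the body with radial function $\varphi^{1/(N-1)}$, this says
$$\|\mathcal R\varphi\|_N\le\|\varphi\|_{N/(N-1)}.\tag{2}$$
By approximation, (2) holds for all bounded Borel $\varphi\ge0$.

The variance estimate in the first lemma, and the device of cutting one dimension at a time, follow Klartag and Regev [KR].

**Lemma 6.** Let $\varphi>0$ on $S^{N-1}$ have mean $1$ and $\operatorname{osc}\varphi\le\beta$, where $1\le\beta\le N/12$. For $2\le t\le N/(2\beta)$,
$$\mathbb E(\mathcal R\varphi)^t\le\exp(11t^2\beta^2/N^2).$$

*Proof.* Put $r=\mathcal R\varphi$ and $Q=N/\beta$. Let $\varphi_\ell$ be the component of $\varphi$ of degree $2\ell$. For $p\ge2$, Hölder's inequality, (1) and Nelson's inequality give
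$$\|\varphi_\ell\|_2^2=\mathbb E[\varphi\varphi_\ell]\le e^{\beta/p}p^\ell\|\varphi_\ell\|_2.$$
For $1\le\ell\le\beta/2$, take $p=\beta/\ell$ to get $\lambda_\ell\|\varphi_\ell\|_2\le(e\beta/(N-1))^\ell$.

Let $\ell_0=\lfloor\beta/2\rfloor+1$, so $\beta/2<\ell_0\le\beta$. The components of $r$ with $\ell\ge\ell_0$ have combined $L^2$ norm at most
$$\lambda_{\ell_0}\|\varphi\|_2\le\lambda_{\ell_0}e^{\beta/2}\le(e\beta/(N-1))^{\ell_0}.$$
Since $e\beta/(N-1)\le3/Q\le1/4$, summing gives $\|r-1\|_2\le4/Q$.

Next, (2) and (1) give $\|r\|_Q\le\|r\|_N\le e^{1/Q}$, so $\mathbb Er^Q\le e$. By Taylor's theorem,
$$r^t\le1+t(r-1)+\tfrac{t^2}2(r-1)^2\max(1,r)^{t-2}.$$
For $r>1$ we have $r-1\le r\log r$ and $\log r\le\frac4{eQ}r^{Q/4}$. As $t\le Q/2$, it follows that $(r-1)^2r^{t-2}\le16r^Q/(eQ)^2$. Using $\mathbb Er=1$,
$$\mathbb Er^t\le1+\frac{t^2}{2Q^2}\Big(16+\frac{16}e\Big)\le1+\frac{11t^2}{Q^2}.\qquad\square$$

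**Lemma 7.** Let $M\le N/2$, $\beta\ge1$, $t\ge2$ and $t\beta\le N/12$. Let $\varphi>0$ on $S^{N-1}$ have $\operatorname{osc}\varphi\le\beta$. For $V\in\mathrm{Gr}_M(\mathbb R^N)$, let $\bar\varphi(V)$ be the average of $\varphi$ over the unit sphere of $V^\perp$. Then
$$\|\bar\varphi\|_t\le\exp(22t\beta^2/N)\,\mathbb E\varphi.$$

*Proof.* Generate $V^\perp$ by passing $M$ times to a uniformly random hyperplane of the current space. The current dimension is always at least $N/2$. So Lemma 6 applies, conditionally at each step, to the normalized restriction of $\varphi$. Each step multiplies the $t$-th moment of the current average by at most $\exp(44t^2\beta^2/N^2)$, and there are at most $N/2$ steps. $\square$

We now pass from the sphere to the Grassmannian by duality.

**Lemma 8.** Let $1\le M\le N/2$ and $K\ge1$. Let $f>0$ on $\mathrm{Gr}_M(\mathbb R^N)$ have mean $1$ and $\operatorname{osc}f\le K$. Put $h(u)=f_{u^\perp}$ for $u\in S^{N-1}$. Then $\mathbb Eh^q\le4$ for $0<q\le\frac1{92}\sqrt{N/K}$.

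*Proof.* We have $\mathbb Eh=1$ and $h\le e^K$. If $K>N/144$, then $q\le1$ and Jensen's inequality suffices. Assume $K\le N/144$, and put $\kappa=\sqrt{K/N}$.

Fix $x>1$ such that $B=\{h>x\}$ has positive measure $e^{-b}$. Put $\beta=b+1$. We claim that
$$\log x\le46\kappa\beta.\tag{3}$$
If $\beta>\sqrt{NK}/2$, then $\log x\le K\le2\kappa\beta$, as required.

Otherwise, put $t=\sqrt{NK}/\beta\ge2$, so that $t\beta\le N/12$. The function $\varphi=1+e^b\mathbf 1_B$ has mean $2$ and $\operatorname{osc}\varphi\le\beta$. A uniform pair $(u,V)$ with $u\perp V$ can be sampled in either order, so $\mathbb E[h\varphi]=\mathbb E[f\bar\varphi]$. Hölder's inequality, (1) and Lemma 7 now give
$$2\sqrt x\le1+x\le\mathbb E[h\varphi]\le\|f\|_{t/(t-1)}\|\bar\varphi\|_t\le2\exp\Big(\frac Kt+\frac{22t\beta^2}N\Big)=2e^{23\kappa\beta}.$$
This proves (3).

Thus $\Pr(h>x)\le e\,x^{-1/(46\kappa)}$ for all $x>1$. Hence $\Pr(h^q>y)\le e\,y^{-2}$ for $y>1$, and $\mathbb Eh^q\le1+e\le4$. $\square$

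*Proof of Theorem 5.* Generate $E$ by passing $k$ times to a uniformly random hyperplane. The current dimension $N'$ satisfies $N'\ge N/2\ge2M$, and $q\le\frac1{92}\sqrt{N'/K}$. Apply Lemma 8 conditionally to the normalized restriction of $f$. Each step multiplies the $q$-th moment by at most $4$. $\square$

## 3. Rare events stay rare after adversarial deletions

A *mixing scheme* consists of a random seed $g$ and, for each $S\subset[n]$ with $|S|\le\varepsilon n$, a randomized map $\Gamma_S:(\mathbb R^d)^n\to(\mathbb R^d)^m$. The map $\Gamma_S$ may use $g$, but it does not read the points indexed by $S$. We write $\Gamma_Sa(x)$ for the expectation of $a(\Gamma_S(x))$ with $x$ and $g$ fixed.

**Theorem 9.** There is a universal constant $C_1$ with the following property. Let $n=192m$ and $0<\varepsilon\le1/192$. There is a mixing scheme such that
$$\mathbb E_{g,\,X\sim P^n}\ \max_{|S|\le\varepsilon n}\Gamma_Sa(X)\le e^{-K/4}$$
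for every Gaussian law $P$, every Borel $a:(\mathbb R^d)^m\to[0,1]$ and every $K$ satisfying
$$\mathbb E_{P^m}a\le e^{-K},\qquad C_1\big(1+m\varepsilon^2\log^2(1/\varepsilon)\big)\le K\le m.$$
For laws with a given covariance $\Sigma$, there is a scheme for which $\log^2(1/\varepsilon)$ can be replaced by $\log(1/\varepsilon)$.

Put $k=\lceil\varepsilon n\rceil$, so $1\le k\le m$. Either $k=1$ or $\varepsilon n\le k\le2\varepsilon n$. Therefore
$$\frac{k^2}n\log^j\frac{en}k\le C\big(1+m\varepsilon^2\log^j(1/\varepsilon)\big)\qquad(j=1,2).\tag{4}$$

### 3.1 Proof for known covariance

Enlarge $S$ to size $k$ by a fixed rule. Let $\bar X$ be the mean of all points, and $\bar X_{-S}$ the mean of those outside $S$. Using fresh noise, form
$$y=\bar X_{-S}+N\Big(0,\big(\tfrac1m-\tfrac1{n-k}\big)\Sigma\Big).$$
Output $(y+G_i-\bar G)_{i\le m}$, where the $G_i\sim N(0,\Sigma)$ are fresh and independent, with mean $\bar G$. For fixed $S$, the output has law $P^m$. Let $b(y)$ be the conditional expectation of $a$ given $y$. Then $\mathbb Eb(y)^2\le e^{-K}$ and $\Gamma_Sa(X)=\mathbb E[b(y)\mid X]$.

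The Gaussian pair $(\bar X_{-S}-\bar X,\ y-\bar X)$ is independent of $\bar X$. After standardizing on the range of $\Sigma$, its cross-covariance is $\rho I$, where
$$\rho^2=\frac{1/(n-k)-1/n}{1/m-1/n}\le\frac k{n-k}.$$
Nelson's inequality with $q=n/k$ gives
$$\mathbb E[(\Gamma_Sa)^q\mid\bar X]^{1/q}\le\mathbb E[b(y)^2\mid\bar X]^{1/2}.$$
The right side does not depend on $S$. Bounding the maximum over $S$ by the $\ell_q$ norm, we obtain
$$\mathbb E\max_S\Gamma_Sa\le\binom nk^{1/q}e^{-K/2}\le\exp\Big(\frac{k^2}n\log\frac{en}k-\frac K2\Big).$$
By (4), this is at most $e^{-K/4}$ when $C_1$ is large. $\square$

### 3.2 Proof for arbitrary Gaussians

Let $P=N(\mu,\Sigma)$. Put $M=16m$ and $N=64m$, so that $n=3N$.

**Step 1: make the data rotation invariant.** Let the seed $g$ be uniform on the sphere of radius $\sqrt N$ in $\mathbb R^N$. Take consecutive disjoint blocks $I_1,\dots,I_N\subset[n]$ with $|I_i|=\lfloor g_i^2\rfloor+2$. Their total size is at most $3N$, so they fit.

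Since $|I_i|\ge\max(2,g_i^2)$, we can choose, measurably in $g$, a unit vector $u_i\in\mathbb R^{I_i}$ whose coordinates sum to $g_i$. Let $Z$ be the $N\times(d+1)$ matrix with rows
$$Z_i=\Big(g_i,\ \sum_{j\in I_i}u_{ij}X_j\Big).$$
Then $Z=[\,g,\ g\mu^\top+G\,]$, where $G$ is independent of $g$ and has independent $N(0,\Sigma)$ rows. Hence $OZ$ has the same law as $Z$ for every $O\in O(N)$.

**Step 2: recover samples from $M$ rows.** Define a map $\Psi$ on $M\times(d+1)$ matrices $[h,H]$, where $h$ is the first column. If $|h|^2<m$, set $\Psi=0$. Otherwise take the reflection (or the identity) that sends $h$ to
$$\big(\mathbf 1_m,\ \sqrt{|h|^2-m},\ 0,\dots,0\big).$$
Let $T$ consist of its first $m$ rows, and set $\Psi=TH$.

Apply $\Psi$ to the first $M$ rows $Z_{[M]}$ of $Z$. Conditionally on any $h$ with $|h|^2\ge m$, the output has law $P^m$, because $T$ has orthonormal rows and $Th=\mathbf 1_m$.

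Moreover, $|h|^2$ has the law of $N\sum_{i\le M}\zeta_i^2/\sum_{i\le N}\zeta_i^2$ for independent standard Gaussians $\zeta_i$. Chernoff bounds give
$$\Pr(|h|^2<m)\le\Pr(\chi^2_M<M/2)+\Pr(\chi^2_N>2N)\le e^{-M/16}+e^{-N/8}\le2e^{-m}.$$
Since $K\le m$,
$$\mathbb E\,a(\Psi(Z_{[M]}))\le3e^{-K}.\tag{5}$$

**Step 3: define the scheme.** Given $S$ and $g$, choose by a fixed rule a set $J\subset[N]$ of size $k$ containing every $i$ for which $I_i$ meets $S$. Let $E_J\subset\mathbb R^N$ be the subspace of vectors vanishing on $J$. Draw a uniformly random $M\times N$ matrix $W$ with orthonormal rows in $E_J$, and output $\Psi(WZ)$. This does not read the points indexed by $S$, and it uses neither $\mu$ nor $\Sigma$.

**Step 4: bound the maximum.** For a fixed matrix $z$ and $V\in\mathrm{Gr}_M(\mathbb R^N)$, define
$$f^z(V)=e^{-K}+\mathbb E_W\,a(\Psi(Wz)),$$
where the rows of $W$ form a uniformly random orthonormal basis of $V$. Then
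$$\operatorname{osc}f^z\le2K,\qquad \Gamma_Sa(X)\le f^Z_{E_J},\qquad f^{Oz}_{E_J}=f^z_{O^\top E_J}.$$

Let $O$ be uniform on $O(N)$. Each $O^\top E_J$ is then a uniform subspace of codimension $k$. Put $q=\max\{1,\frac1{131}\sqrt{N/(2K)}\}$. Theorem 5 gives
$$\mathbb E_O\big(f^{Oz}_{E_J}\big)^q\le4^k\big(f^z_{\mathbb R^N}\big)^q,$$
the case $q=1$ being trivial. Bounding the maximum by the $\ell_q$ norm,
$$\mathbb E_O\max_{|J|=k}f^{Oz}_{E_J}\le\Big(4^k\binom Nk\Big)^{1/q}f^z_{\mathbb R^N}.$$

Now average over $z=Z$. Rotation invariance removes $O$ from the left side. Together with (5), it also gives $\mathbb Ef^Z_{\mathbb R^N}\le4e^{-K}$. Therefore
$$\mathbb E\max_S\Gamma_Sa(X)\le4\exp\Big(-K+C\sqrt{K/n}\ k\log\frac{en}k\Big).$$
By (4), for large $C_1$ this is at most $4e^{-K/2}\le e^{-K/4}$. $\square$

## 4. The equivalence

### Proof of Theorem 2(a)

Use the scheme of Theorem 9 with $2\varepsilon$ in place of $\varepsilon$. Let $Q_S^y$ be the law, given $g$, of the clean estimator applied to $\Gamma_S(y)$. Write $B(t,r)$ for a closed ball, and fix a dense sequence $t_1,t_2,\dots$ in the metric space.

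On input $Y$, call $t_i$ *admissible* if there is a set $T$ with $|T|\le\varepsilon n$ such that
$$Q^Y_{T\cup T'}\big(B(t_i,2r)\big)>\tfrac12\qquad\text{for all }T'\text{ with }|T'|\le\varepsilon n.$$
Output the first admissible point, or $t_1$ if there is none.

Fix $P$. Let $a(w)$ be the probability that the clean estimator, on input $w$, falls outside $B(\tau(P),r)$. By Theorem 9 and Markov's inequality, with probability at least $1-2e^{-K/4}$,
$$Q_S^X\big(B(\tau(P),r)\big)>\tfrac12\qquad\text{for all }|S|\le2\varepsilon n.\tag{6}$$

Assume (6), and let $Y$ differ from $X$ on a set $T_0$ of size at most $\varepsilon n$. Then $Q^Y_S=Q^X_S$ whenever $S\supset T_0$. So any $t_i$ within $r$ of $\tau(P)$ is admissible, with $T=T_0$.

Conversely, suppose $t_i$ is admissible with witness $T$. The measure $Q^Y_{T\cup T_0}$ gives mass greater than $1/2$ to both $B(t_i,2r)$ and $B(\tau(P),r)$. These balls therefore meet, so $t_i$ is within $3r$ of $\tau(P)$. $\square$

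### Proof of Theorem 2(b)

This is the standard blowing-up argument, and it does not use Gaussianity. Let $Q^y$ be the law of the estimator on input $y$, and put
$$A=\{y:Q^y(B(\tau(P),r))\le1/2\}.$$
Outside $A$, the first $t_i$ with $Q^y(B(t_i,2r))>1/2$ is within $3r$ of $\tau(P)$. It remains to bound $P^n(A)$, and we may assume $A\neq\emptyset$.

Let $D=d_H(X,A)$. Robustness and Markov's inequality give $\Pr(D>\varepsilon n)\ge1/3$. For $\lambda>0$, the bounded-differences inequality gives
$$\Pr(D=0)\Pr(D>\varepsilon n)\,e^{\lambda\varepsilon n}\le\mathbb Ee^{-\lambda D}\,\mathbb Ee^{\lambda D}\le e^{\lambda^2n/4}.$$
Taking $\lambda=2\varepsilon$ yields $P^n(A)\le3e^{-n\varepsilon^2}$. $\square$

### Proof of Theorem 1

Testing is estimation of $\tau\in\{0,1\}$ with $r=1/4$.

Suppose a test has clean error $p\le\min\{1/3,3e^{-x}\}$, where $x\ge0$. Then $4p(1-p)\le\min\{8/9,12e^{-x}\}\le e^{-(1+x)/40}$. So the majority of $\ell$ independent runs, with $\ell$ odd, has error at most
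$$(4p(1-p))^{\ell/2}\le e^{-\ell(1+x)/80}.\tag{7}$$

*Lower bound.* Let $n=n_{\rm rob}(\varepsilon)<\infty$. By Theorem 2(b), some test on $n$ samples has clean error at most $\min\{1/3,3e^{-n\varepsilon^2}\}$. Applying (7) with $\ell=161$ gives $n_{\rm conf}(\varepsilon/13)\le161n$.

*Upper bound.* Put $\eta=\sqrt{80C_0}\,\varepsilon L$, which is at most $1$ when $\varepsilon\le c$. Suppose $n_{\rm conf}(\eta)<\infty$. Fix an odd constant $\ell\ge80C_0$, and let $m=\ell\,n_{\rm conf}(\eta)$. By (7), some test on $m$ samples has clean error at most $e^{-K}$, where $K=(\ell+m\eta^2)/80$. This $K$ meets the conditions of Theorem 2(a). So $192m$ samples give $\varepsilon$-robust error at most $2e^{-3}<1/3$. $\square$

### Proof of Corollary 3

Take a large odd constant $\ell$, and put
$$m=\ell m_0,\qquad K=\ell/80,\qquad n=192m,\qquad \varepsilon=\frac1{\sqrt n\log n}.$$
Then $m\varepsilon^2L^2\le1$. By (7) with $x=0$ and Theorem 2(a), there is a test $\phi_g$, deterministic given its seed, that with probability at least $0.9$ is correct on all samples within Hamming distance $k=\varepsilon n$ of $X$. For large $\ell$ we have $k\ge4\sqrt{m_0}/\log(2m_0)$. This proves the first claim.

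For privacy we use the usual distance construction (see [HKMN]). The function $D(y)=\min\{k,\ d_H(y,\{\phi_g=0\})\}$ has sensitivity at most $1$. So rejecting when $D(y)+\mathrm{Laplace}(1/\xi)>k/2$ is $\xi$-private. With probability at least $0.9$, $D(X)$ equals $0$ under the null and $k$ under the alternative. The error is therefore at most $0.1+\frac12e^{-k\xi/2}<1/3$. $\square$

## 5. Proof of Theorem 4

We prove three bounds:

1. $n_{\rm conf}(\eta)\ge c\Phi(\eta/2)$ for all $\eta>0$.
2. $n_{\rm conf}(\eta)\le C\Phi(C\eta)$ for $\eta\le c\gamma$.
3. $n_{\rm rob}(\varepsilon)\le C\Phi(\gamma)$ for $\varepsilon\le c\gamma$.

Since $\Phi$ is nondecreasing, these and Theorem 1 imply Theorem 4. The arguments adapt standard methods for clean data; compare [CCT, LGS] for sparse means.

### 5.1 Clean lower bounds

Put a prior on the alternative. Let $\chi$ be the second moment of the resulting $n$-sample likelihood ratio under the standard Gaussian null. If a test has error at most $\delta=\frac13e^{-n\eta^2}$, Cauchy–Schwarz gives $2/3\le\sqrt{\chi\delta}$. Hence
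$$\log\chi\ge\tfrac14+n\eta^2.\tag{8}$$

**(M) and (U).** Take $\Sigma=I$. Let $\theta,\theta'$ be independent and uniform among vectors with exactly $s$ nonzero entries, each equal to $\pm\gamma/\sqrt s$. Put $t=n\gamma^2/s$ and $u=d\eta^2/(s\gamma^2)$. The overlap $H$ of the two supports is hypergeometric. Hoeffding's comparison with the binomial gives
$$\chi=\mathbb Ee^{n\langle\theta,\theta'\rangle}=\mathbb E(\cosh t)^H\le\exp\Big(\frac{s^2}d(\cosh t-1)\Big).$$
In particular, (8) implies
$$\frac{s^2}d(\cosh t-1)\ge\frac18+\frac{n\eta^2}2.\tag{9}$$
The first term on the right forces $t\ge\log(1+\sqrt d/(2s))$. Since $(\cosh t-1)/t\le(e^t-1)/2$, the second forces $t\ge\log(1+u)$. So (9) implies $n\ge cF(\eta)$.

For the other two problems we use a Gaussian integral. Let $p_\Sigma$ be the density of $N(0,\Sigma)$. For symmetric $\Delta,\Delta'$ of operator norm less than $1$,
$$\int p_{I+\Delta}\,p_{I+\Delta'}/p_I=\det(I-\Delta\Delta')^{-1/2}.$$

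**(R).** Use the same prior. The pair $(x,y)$ is centered Gaussian with covariance $I+\Delta$, where $\Delta=\begin{pmatrix}0&\theta\\\theta^\top&\gamma^2\end{pmatrix}$. With $\rho=\langle\theta,\theta'\rangle$, a Schur complement gives
$$\det(I-\Delta\Delta')=(1-\rho-\gamma^2)(1-\rho+\gamma^2).$$
We have $|\rho|\le\gamma^2\le1/4$, and $-\log(1-z)\le z+z^2$ for $|z|\le1/2$. Thus $\chi\le e^{2n\gamma^4}\,\mathbb Ee^{n\rho}$. So (8) implies (9) whenever $\eta\ge2\gamma^2$ or $n\gamma^4\le1/16$. This gives $n\ge c\Phi(\eta/2)$.

**(C).** Let $p=\lfloor d/2\rfloor$ and $b=\gamma^2/(2p)$. Take $\Delta=\sqrt b\begin{pmatrix}0&O\\O^\top&0\end{pmatrix}$ with $O$ uniform on $O(p)$, padded with zeros if $d$ is odd. Then $\|\Delta\|_F=\gamma$. Expanding the log-determinant as a power series,
$$\chi=\mathbb E\det(I-bO)^{-n}\le e^{npb^2}\,\mathbb Ee^{nb\operatorname{tr}O}.$$

The moment $\mathbb E(\operatorname{tr}O)^j$ is the dimension of the space of $O(p)$-invariant $j$-tensors. By the first fundamental theorem of invariant theory, this space is spanned by tensors indexed by perfect matchings of $[j]$. Hence $\mathbb Ee^{x\operatorname{tr}O}\le e^{x^2/2}$.

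With $x=nb$, we get $\log\chi\le x^2/2+x/8\le x^2+1/8$. By (8), $n^2b^2\ge1/8+n\eta^2$. Therefore $n\ge c(d/\gamma^2+d^2\eta^2/\gamma^4)$.

### 5.2 Clean upper bounds

Let $n$ be even and put $K=3+n\eta^2$. It suffices to achieve error $5e^{-K}$.

**Lemma 10.** Let $U\sim N(R_1v,\Sigma)$ and $V\sim N(R_2v,\Sigma)$ be independent, where $\Sigma\preceq I$ and $v$ is an $s$-sparse unit vector. A test depending only on $s,d,K$ distinguishes $R_1=R_2=0$ from $R_1,R_2\ge R$ with error at most $3e^{-K}$, provided
$$R^2\ge C\big(K+s\log(1+\sqrt{dK}/s)\big).$$

*Proof.* Put
$$z=\sqrt{2K},\qquad \lambda=2\sqrt{\log(1+\sqrt{dK}/s)},\qquad D=\sqrt d\,e^{-\lambda^2/4}.$$
Apply $\psi(x)=\operatorname{sign}(x)(|x|-\lambda)_+$ coordinatewise, and reject if $\langle\psi(U),V\rangle>z|\psi(U)|$. Conditioning on $U$ shows that the null error is at most $e^{-K}$.

Under the alternative, write $U=R_1v+G$. The map $\psi$ is $1$-Lipschitz, and $\mathbb E\psi(G_j)^2\le e^{-\lambda^2/2}$. By Gaussian concentration, with probability at least $1-2e^{-K}$ we have $\langle G,v\rangle\ge-z$ and $|\psi(G)|\le D+z$. On this event,
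$$\langle\psi(U),v\rangle\ge R_1-z-\lambda\sqrt s\ge R_1/2,\qquad|\psi(U)|\le2R_1+D.$$
Given such a $U$, the variable $\langle\psi(U),V\rangle/|\psi(U)|$ is Gaussian with variance at most $1$ and mean at least $R^2/(4R+2D)$. The inequality $x/(1+x)\le\log(1+x)$ gives $zD\le\sqrt2\,s\log(1+\sqrt{dK}/s)$. So this mean exceeds $2z$, and the conditional error is at most $e^{-K}$. $\square$

**(M), (U) and (R).** Split the sample in half. For (M) and (U), let $U,V$ be the two sample means multiplied by $\sqrt{n/2}$.

For (R), use $\sum_iy_ix_i/|y|$ on each half, where $y$ is the vector of responses in that half. Given the responses, this statistic is Gaussian with mean $|y|\theta/(1+|\theta|^2)$ and covariance $I-\theta\theta^\top/(1+|\theta|^2)$. Except with probability $e^{-n/32}$, we have $|y|^2\ge(1+|\theta|^2)n/4$. Under the alternative, the mean then has norm at least $\gamma\sqrt n/3$.

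In all three problems, Lemma 10 therefore gives error $5e^{-K}$ once
$$n\gamma^2\ge C\Big(3+n\eta^2+s\log\big(1+\sqrt{3d}/s+\sqrt{tu}\big)\Big),\tag{10}$$
with $t,u$ as in Section 5.1.

Let $\Lambda=\log(1+\sqrt d/s+u)$, and write $t=A\Lambda$ with $A\ge1$, so that $n=AF(\eta)$. Each of $\Lambda$, $u$ and $\sqrt d/s$ is at most $e^\Lambda-1$. So the logarithm in (10) is at most
$$\log\big(1+4\sqrt A(e^\Lambda-1)\big)\le4\sqrt A\,\Lambda.$$
Also $s\Lambda\ge\log2$. Thus, when $\eta\le c\gamma$, (10) holds for all $A$ above a universal constant. This gives $n_{\rm conf}(\eta)\le CF(\eta)$.

In (R), one can instead reject when $\sum_iy_i^2>n(1+\gamma^2/2)$. This test has error at most $e^{-cn\gamma^4}$. Hence $n_{\rm conf}(\eta)\le C\gamma^{-4}$ when $\eta\le c\gamma^2$.

**(C).** If $\eta\le c\gamma$ and $n$ is a sufficiently large constant multiple of $\Phi(\eta)$, then
$$n\gamma^2\ge C(K+d\sqrt K).\tag{11}$$
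Let $\hat\Sigma_1,\hat\Sigma_2$ be the empirical second-moment matrices of the two halves. Put $n'=n/2$ and $\kappa=\sqrt{K/n'}\le1$. We use two estimates.

First, Bernstein's inequality for Gaussian quadratic forms gives, for fixed symmetric $B$ and either sign,
$$\Pr\big(\pm\langle B,\hat\Sigma_i-\Sigma\rangle>4\kappa\|\Sigma\|_{\rm op}\|B\|_F\big)\le e^{-K}.$$

Second, with probability at least $1-2e^{-K}$,
$$\|\hat\Sigma_1-\Sigma\|_F\le C\|\Sigma\|_{\rm op}(d+\sqrt K)/\sqrt n.$$
To see this, let $s_j$ be the singular values of $G/\sqrt{n'}$, where $G$ is a standard Gaussian $n'\times d$ matrix. The function $(\sum_j(s_j-1)^2)^{1/2}$ is $1/\sqrt{n'}$-Lipschitz in $G$. Its mean square is at most $\mathbb E\sum_j(s_j^2-1)^2=d(d+1)/n'$. Also $\max_js_j\le4$ except with probability $e^{-K}$, and then $|s_j^2-1|\le5|s_j-1|$. Gaussian concentration gives the estimate.

Now set $B=\hat\Sigma_1-I$, and reject if $\langle B,\hat\Sigma_2-I\rangle>4\kappa\|B\|_F$. The null error is at most $e^{-K}$.

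Under the alternative, put $\delta=\|\Sigma-I\|_F$ and $\sigma=1+\delta\ge\|\Sigma\|_{\rm op}$. With probability at least $1-4e^{-K}$,
$$\begin{aligned}\langle B,\hat\Sigma_2-I\rangle-4\kappa\|B\|_F&\ge\delta^2-4\kappa\sigma\delta-8\kappa\sigma\|B\|_F\\&\ge\delta^2-12\kappa\sigma\delta-C\sigma^2(d\sqrt K+K)/n.\end{aligned}$$
Since $\delta/\sigma\ge\gamma/2$, this is positive when the constant in (11) is large enough.

### 5.3 The bound $n_{\rm rob}(\varepsilon)\le C\Phi(\gamma)$

In each problem there is a class of sets $A$, with known numbers $p_A$, having two properties. Every null law satisfies $P(A)\le p_A$ for all $A$. Every alternative satisfies $P(A)\ge p_A+c\gamma$ for some $A$.

- For (M) and (U), use $\{\langle v,x\rangle>0\}$ with $v$ $s$-sparse and $p_A=1/2$. Under the alternative, take $v=\theta$.
- For (R), use $\{y\langle v,x\rangle>0\}$ with $v$ $s$-sparse and $p_A=1/2$. For $v=\theta$, the probability is $\frac12+\frac1\pi\arctan|\theta|$.
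- For (C), use $\{x^\top Bx\le b\}$, with $p_A$ its null probability. These sets attain the total variation distance between $N(0,\Sigma)$ and $N(0,I)$, which is at least $\frac1{100}\min\{1,\|\Sigma-I\|_F\}$ [DMR].

The VC dimension is $O(s\log(ed/s))$ in the sparse problems and $O(d^2)$ in (C). By the VC inequality, $C\Phi(\gamma)$ samples estimate all the $P(A)$ to within a small multiple of $\gamma$, with probability at least $2/3$. Corruption changes each empirical frequency by at most $\varepsilon$. So the test that rejects when some frequency exceeds $p_A+c\gamma/2$ is robust whenever $\varepsilon/\gamma$ is below a small constant. This completes the proof of Theorem 4. $\square$
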